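\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\ld}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}

\title{On the limit law of the ground state eigenvalue\\ among Bernoulli obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H=-\Delta+V$ on $\Z^d$, $d\ge2$, where the $V(y)$ are independent and their common law has an isolated atom at its minimum $0$. Soft and hard Bernoulli obstacles are the main examples. With $N$ the integrated density of states and $I(E)=\mathrm{const}\cdot E^{-d/2}$ its Lifshitz exponent, we prove that
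\[
N\bigl(E+s/|I'(E)|\bigr)=e^{s}N(E)\,(1+o(1))
\]
as $E\downarrow0$. It follows that the ground state eigenvalue in a box of side $L$ has Gumbel fluctuations of order $(\log L)^{-1-2/d}$, and that the lowest eigenvalues converge to a Poisson process. This answers a question of Ding and Xu. The proof rests on two changes of the environment: adding or removing a lattice hyperplane, and flipping sites that are almost shielded from the ground state.
\end{abstract}

\section{Introduction}

We study the lowest eigenvalues of $H=-\Delta+V$ on $\Z^d$, $d\ge 2$. The variables $V(y)\in[0,\infty]$ are independent and identically distributed, and for some $b>0$,
\begin{equation}\label{hyp}
0<p:=\PP(V(0)=0)<1,\qquad \PP(0<V(0)<b)=0 .
\end{equation}
A site with $V(y)>0$ is an \emph{obstacle}. The case $V\in\{0,b\}$ is the Anderson--Bernoulli model. The case $V\in\{0,\infty\}$ is the Dirichlet Laplacian of site percolation.

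For finite $\La\subset\Z^d$, call a function \emph{admissible} if it vanishes outside $\La$ and wherever $V=\infty$. Let $H_\La$ be the operator given on admissible functions by the form
\[
\En(u)=\|\nabla u\|^2+\sum_yV(y)u(y)^2,\qquad \|\nabla u\|^2=\sum_{\text{edges }\{y,z\}}(u(y)-u(z))^2 .
\]
Its eigenvalues are $\ld_1(\La)\le\ld_2(\La)\le\cdots$, and $N_\La(E)$ counts those not exceeding $E$. With $\La_L=\{1,\dots,L\}^d$, the integrated density of states is $N(E)=\lim L^{-d}\,\EE N_{\La_L}(E)$.

A small eigenvalue is produced by a large ball free of obstacles. Let $\omega_d$ be the volume of the unit ball of $\R^d$, let $\ld_*$ be its principal Dirichlet eigenvalue, and put $\nu=-\log p$. Define
\begin{equation}\label{scales}
R=(\ld_*/E)^{1/2},\qquad I(E)=\nu\omega_dR^d,\qquad \sigma(E)=\frac1{|I'(E)|}=\frac{2E}{d\,I(E)} .
\end{equation}
The Lifshitz law $\log N(E)\sim-I(E)$ is classical; see \cite{DV,An,BK1}.

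Our starting point is the work of Cambronero, Ram\'{\i}rez and Rider \cite{CRR} on Hill's operator with White Noise potential. They went beyond the leading factor $\exp(-\frac83\mu^{3/2})$ in the tail of the ground state density $f(\mu)$. At that precision one sees that $f(\mu+s/(4\sqrt\mu))/f(\mu)\to e^{-s}$, which is the kind of regularity behind McKean's limit law \cite{Mc} for long intervals. They also observed that, for obstacle potentials in higher dimensions, the almost sure behavior of the ground state was well understood while its distribution was not, and they raised the question of universality. We show that the same regularity holds throughout the class (\ref{hyp}).

\begin{thm}\label{thm:ratio}
For every $s\in\R$,
\[
\lim_{E\downarrow0}\frac{N(E+s\sigma(E))}{N(E)}=e^s .
\]
\end{thm}

This determines the bottom of the spectrum in a large box. Put
\[
E_L=\inf\{E:N(E)\ge L^{-d}\},\qquad c_*=\ld_*\Bigl(\frac{\nu\omega_d}{d}\Bigr)^{2/d},\qquad \sigma_L=\frac{2c_*}{d^2}(\log L)^{-1-2/d},
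\]
so that $E_L\sim c_*(\log L)^{-2/d}$. Let $\psi_k$ be orthonormal eigenfunctions of $H_{\La_L}$, and let $x_k$ be a coordinatewise median of $\psi_k^2$. For a Euclidean ball $B$, let $\ph_B$ be its positive $L^2$-normalized Dirichlet ground state, extended by zero.

\begin{thm}\label{thm:poisson}
Fix $k_0$. As $L\to\infty$, the points
\[
\Bigl(\frac{\ld_k(\La_L)-E_L}{\sigma_L},\ \frac{x_k}{L}\Bigr),\qquad 1\le k\le k_0,
\]
converge jointly in law to the $k_0$ points with smallest first coordinate of a Poisson process on $\R\times[0,1]^d$ of intensity $e^s\,ds\,dz$. In particular
\[
\PP\bigl(\ld_1(\La_L)>E_L+s\sigma_L\bigr)\to\exp(-e^s),
\]
and $(\ld_2(\La_L)-\ld_1(\La_L))/\sigma_L$ is asymptotically exponential with mean one. With a suitable choice of sign, $\psi_k-\ph_{B(x_k,R(E_L))}\to0$ in $\ell^2(\Z^d)$, in probability.
\end{thm}

The scale $\sigma_L$ depends on the law of $V$ only through $p$. Everything else about that law is absorbed in the centering, which we specify only as a quantile of $N$. The restriction $d\ge2$ is needed. For hard obstacles on $\Z$, $N$ jumps by factors close to $1/p$ along a sequence of energies tending to zero.

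Limit theorems of this type are known for White Noise on the line \cite{Mc,DL}, and on the lattice for unbounded potentials with doubly exponential or heavier tails \cite{BK2,As}. There the relevant wells do not grow with $L$. Edge statistics for laws with a density are studied in \cite{GK}. For Bernoulli potentials, localization near the edge is known \cite{BoK,DS,LLZ}. Ding and Xu \cite{DX} and Ding, Fukushima, Sun and Xu \cite{DFSX2} proved that the walk among hard Bernoulli obstacles settles in a single ball. The scaling limit of the extremal eigenvalues is posed as an open question in \cite[Section 1.4]{DX}. In the continuum, Sznitman \cite{Sz1,Sz2} bounded the fluctuations of $\ld_1$ among Poissonian obstacles. For hard spheres he proved in \cite{Sz3} a lower bound of order $(\log L)^{-1-2/d}$ on the spectral gap, by slightly dilating the Poisson cloud.

The difficulty is one of resolution. Changing $E$ by $\sigma(E)$ changes the volume of the empty ball by $O(1)$, while its boundary has about $R^{d-1}$ sites. A lattice configuration cannot be dilated, and a Bernoulli variable cannot be varied continuously. We therefore proceed in two steps.

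First we add or remove one lattice hyperplane. This identifies the slope of $\log N$ over energy intervals of length $\sigma R^{d-1-c}$, for a small $c>0$. Next we show that the boundary of the ball carries many copies of a fixed pattern, each containing a site whose flip moves the eigenvalue by $o(\sigma)$. The number of these sites that are occupied controls the slope of $\log N$ on long and short intervals alike. The first step fixes this number, and the slope at scale $\sigma$ follows.

The second step is modeled on Kesten's pattern and ratio theorems for self-avoiding walks \cite{Ke}, and is related to the use of Sperner's lemma in \cite{BoK}. The first is a lattice substitute for Sznitman's dilation. Removing obstacles to gain eigenvalue, and surface order bounds for the boundary of the ball, appear in \cite{DFSX1,DFSX2}. Our level set estimates are in the spirit of Talenti \cite{Ta}.

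The one nonelementary input is the quantitative Faber--Krahn inequality \cite{BDV}. For a bounded open $U\subset\R^d$ with principal Dirichlet eigenvalue $\ld(U)$, it states that
\begin{equation}\label{FK}
|U|^{2/d}\ld(U)-\omega_d^{2/d}\ld_*\ \ge\ c_d\inf\bigl\{|U\triangle B|^2/|U|^2:\ B\text{ a ball},\ |B|=|U|\bigr\}.
\end{equation}

Section 2 describes the ground state on the event that its eigenvalue is small. Section 3 contains the hyperplane argument. The patterns, called switches, are introduced in Section 4, and Section 5 shows that there are enough of them. The two theorems are assembled in Section 6. Section 7 is an appendix with three technical lemmas.

\section{Leading order asymptotics}

From now on $E\downarrow0$, and $R,I,\sigma$ are as in (\ref{scales}). Constants $c,C$ depend only on $d$ and the law of $V$. The symbols $o(\cdot)$ and $R^{o(1)}$ stand for deterministic bounds. Set
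\[
\kappa=\tfrac1{1000},\qquad h=R^{-d/2-1},\qquad D=R^{d-1-10\kappa},\qquad X=\frac{R^{d-1}}{\log R},\qquad \rho=\lceil(\log\log R)^2\rceil .
\]
Here $h$ is the size of the ground state near the boundary of the ball, and $h^2\asymp\sigma$. Let $\ell$ be the least multiple of $2\rho+1$ exceeding $R^{d+3}$. We work in $\La=\La_\ell$, write $\ld_k=\ld_k(\La)$, and put
\[
F(x)=\PP(\ld_1\le E+x\sigma).
\]
Ground states are nonnegative and have norm one. We write $\|u\|_T$ for the $\ell^2$ norm on a set $T$, and $T^+$ for $T$ together with its nearest neighbors.

\subsection{Large deviations}

For $\Omega\subset\La$, let $\partial\Omega$ be its edge boundary in $\Z^d$ and $m(\Omega)$ its number of obstacles. Let $G$ be the event that
\begin{equation}\label{G}
|\Omega|\le\omega_dR^d+C_0\bigl(|\partial\Omega|+m(\Omega)+R^{d-1}\bigr)\log R\qquad\text{for all }\Omega\subset\La .
\end{equation}
Call $V$ \emph{regular} if (\ref{G}) holds with $2C_0$ in place of $C_0$. A potential in $G$ remains regular if obstacles are added, or if at most $R^{d-1}$ sites are changed.

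\begin{lemma}\label{lem:G}
If $C_0$ is large, then $\PP(G^c)\le\exp(-I-R^{d-1}\log R)$. For $|x|\le3X$ we have $F(x)\ge\exp(-I-CR^{d-1})$, and hence $|\La|\,\PP(G^c)=o(F(x))$.
\end{lemma}

\begin{proof}
A finite set is determined by its edge boundary. So there are at most $(C|\La|)^{j+m}$ ways to choose $\Omega$ with $|\partial\Omega|=j$ and to mark $m$ of its sites. The unmarked sites are free of obstacles with probability $p^{|\Omega|-m}$. Therefore
\[
\PP(G^c)\le\sum_{j,m\ge0}(C|\La|/p)^{j+m}\exp\bigl(-I-\nu C_0(j+m+R^{d-1})\log R\bigr),
\]
which gives the first bound.

For the second, take a ball $B$ of radius $R+C$ in $\La$ and let $u(y)$ be the mean of $\ph_B$ over $y+[0,1)^d$. By the inequalities of Jensen and Poincar\'e, $\|\nabla u\|^2\le\ld_*(R+C)^{-2}$ and $\|u\|^2\ge1-O(R^{-2})$. For large $C$, it follows that $\ld_1\le E-R^{-3}\le E-3X\sigma$ whenever the support of $u$ is free of obstacles.
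\end{proof}

\subsection{Level sets}

\begin{lemma}\label{lem:level}
Let $V$ be regular and $E\le\ld\le2E$. Let $\ph\ge0$ be admissible, with $\|\ph\|=1$ and $H_\La\ph\le\ld\ph$. Put $\mu(t)=|\{\ph>t\}|$. Then, for all $t>0$,
\begin{gather}
\|\ph\|_1\le CR^{d/2},\qquad \En(\ph\wedge t)\le CthR^{d-1},\label{flux}\\
\mu(t)\le\omega_dR^d+C(1+h/t)R^{d-1}\log^2R,\label{up}\\
\mu(2h)\ge\omega_d(\ld_*/\ld)^{d/2}-CR^{d-1}.\label{low}
\end{gather}
\end{lemma}

\begin{proof}
Put $\Phi=\ld\|\ph\|_1$. Testing the inequality against $\ph\wedge t$ gives $\En(\ph\wedge t)\le\En(\ph,\ph\wedge t)\le t\Phi$. In particular $m(\{\ph>t\})\le\Phi/(bt)$.

Let $\psi=(\ph\wedge2t-t)_+$. Then $\int_t^{2t}|\partial\{\ph>s\}|\,ds=\sum|\nabla\psi|$ and $\|\nabla\psi\|^2\le2t\Phi$. An edge with $0<|\nabla\psi|<t$ has an endpoint in $\{t<\ph\le2t\}$. By Schwarz's inequality there is thus an $s\in[t,2t)$ with
\begin{equation}\label{per}
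|\partial\{\ph>s\}|\le2\Phi/t+C\bigl((\mu(t)-\mu(2t))\,\Phi/t\bigr)^{1/2}.
\end{equation}
Apply regularity to $\{\ph>s\}$. For $f(t)=\mu(t)-\omega_dR^d$ this yields
\[
f(2t)\le C(R^{d-1}+\Phi/t)\log^2R+\tfrac18\bigl(f(t)-f(2t)\bigr).
\]
Hence $f(2t)\le C(R^{d-1}+\Phi/t)\log^2R+\frac19f(t)$. Since $f$ is bounded, iteration towards $t=0$ gives
\[
f(t)\le C(R^{d-1}+\Phi/t)\log^2R .
\]
Use this in $\|\ph\|_1=\int\mu(t)\,dt$ for $|\La|^{-1}\le t\le R^{-d/2}$, and use $\mu(t)\le|\La|\wedge t^{-2}$ elsewhere. The result is $\|\ph\|_1\le CR^{d/2}+C\ld\|\ph\|_1\log^3R$. So $\|\ph\|_1\le CR^{d/2}$ and $\Phi\le ChR^{d-1}$, which proves (\ref{flux}) and (\ref{up}).

Now let $t\ge h$, take $s$ from (\ref{per}), and let $\tilde w$ be the multilinear interpolation of $w=(\ph-s)_+$. Since $w^2\ge\ph^2-2s\ph$, Lemma \ref{lem:interp} gives
\begin{equation}\label{w}
\int|\nabla\tilde w|^2\le\En(\ph)\le\ld,\qquad \int\tilde w^2\ge1-\frac{Ct}{hR},\qquad |\{\tilde w>0\}|\le\mu(s)+C|\partial\{\ph>s\}| .
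\end{equation}
Put $f_1(t)=\omega_d(\ld_*/\ld)^{d/2}-\mu(t)$. The Faber--Krahn inequality and (\ref{per}) show that
\[
f_1(t)\le C(t/h)R^{d-1}+\tfrac18\bigl(f_1(2t)-f_1(t)\bigr).
\]
Hence $f_1(t)\le C(t/h)R^{d-1}+\frac19f_1(2t)$. Iteration towards $t=\infty$ proves (\ref{low}).
\end{proof}

\subsection{The shape of the ground state}

Write $\|u\|_*^2=\|u\|^2+R^2\|\nabla u\|^2$, both on the lattice and in the continuum.

\begin{prop}\label{prop:shape}
If $V$ is regular, then $\ld_2\ge2^{1/d}E$ and $\ld_1\ge E(1-CR^{-1}\log^2R)$. If in addition $\ld_1\le E+R^{-3}$, the ground state $\ph$ satisfies
\begin{equation}\label{layer}
|\{h<\ph\le2h\}|\le CR^{d-1}\log^2R,\qquad\sum_{\ph\le h}\ph^2\le CR^{-3}\log^2R,
\end{equation}
and there is a ball $B$ of radius $R$, centered at a lattice point, such that
\begin{equation}\label{shape}
\|\ph-\ph_B\|_*^2\le R^{-1/20},\qquad|\mathcal X|\le CR^{d-1/2}\log R .
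\end{equation}
Here $\mathcal X$ consists of the obstacles in $B$ and the sites of $\{\ph>h\}\triangle B$.
\end{prop}

\begin{proof}
Suppose that $\ld_2<\ld:=2^{1/d}E$. Then there are two normalized nonnegative functions with disjoint supports satisfying $H_\La u\le\ld u$. Indeed, take the positive and negative parts of a second eigenfunction or, if it has one sign, the first two eigenfunctions. By (\ref{low}), each exceeds $2h$ on $(2^{-1/2}-o(1))\omega_dR^d$ sites. Their normalized sum then violates (\ref{up}) at $t=h$.

Assume now that $\ld_1\le E+R^{-3}$, and apply Lemma \ref{lem:level} with $\ld=E+R^{-3}$. Both parts of (\ref{layer}) follow from (\ref{up}) and (\ref{low}), since the sum there equals $\int_0^h2t(\mu(t)-\mu(h))\,dt$.

Take $t=h$ in (\ref{per}) and (\ref{w}). Then $|\partial\{\ph>s\}|\le CR^{d-1}\log R$, and $U=\{\tilde w>0\}$ satisfies
\[
|U|\le\omega_dR^d(1+CR^{-1}\log^2R),\qquad\ld(U)\le\ld_1(1+C/R).
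\]
So (\ref{FK}) gives the lower bound on $\ld_1$, and a ball $B$ as in the statement with $|U\triangle B|\le CR^{d-1/2}\log R$. The same bound holds for the number of sites in $\{\ph>h\}\triangle B$, by (\ref{layer}) and the perimeter bound. As $m(\{\ph>h\})\le CR^{d-1}$, the estimate on $\mathcal X$ follows.

Comparing $e^{-R^2H_\La}$ with the free heat kernel gives $\ph\le CR^{-d/2}$. Hence $\int_{B^c}\tilde w^2\le CR^{-1/2}\log R$. Let $B'$ be concentric with $B$ and of radius $R+R^{7/8}$. Let $0\le\chi\le1$ equal one on $B$ and vanish off $B'$, with $|\nabla\chi|\le R^{-7/8}$. The Rayleigh quotient of $\chi\tilde w$ is at most $\ld(B')(1+CR^{-1/9})$. The spectral gap of the ball then gives $\|\chi\tilde w-\ph_{B'}\|_*^2\le CR^{-1/9}$.

Also $\|\ph_{B'}-\ph_B\|_*^2\le CR^{-1/8}$. So $B$ contributes at most $CR^{-1/9}$ to $\|\tilde w-\ph_B\|_*^2$. Since $\|\tilde w\|_*^2\le\|\ph_B\|_*^2+C/R$, the complement of $B$ contributes at most $CR^{-1/18}$. Finally, $\ph_B$ differs from its interpolation by $O(1/R)$ in $\|\cdot\|_*^2$, and $\|\ph-w\|_*^2\le C/R$ by (\ref{flux}). Lemma \ref{lem:interp} transfers the estimate to the lattice.
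\end{proof}

\begin{cor}\label{cor:NF}
Uniformly for $|x|\le2X$,
\[
(\ell+1)^{-d}F(x)\le N(E+x\sigma)\le(1+o(1))\,\ell^{-d}F(x+C/R).
\]
Moreover $\log N(E)\sim-I(E)$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:IMS}, noting that $1/\ell\le C\sigma/R$. By the bound on $\ld_2$ and Lemma \ref{lem:G},
\[
F(x)\le\EE N_\La(E+x\sigma)\le F(x)+|\La|\PP(G^c)=(1+o(1))F(x)
\]
for $|x|\le3X$. This proves the display, and with it the lower bound on $\log N$. The bound on $\ld_1$ gives $N(E(1-CR^{-1}\log^2R))\le2\PP(G^c)$, which is the upper bound.
\end{proof}

\section{Adding and removing a hyperplane}

The estimates above determine $\log F$ only up to errors larger than $R^{d-1}$. For its increments we can gain a power of $R$.

\begin{prop}\label{prop:slope}
For $|x|,|x'|\le X$,
\[
|\log F(x)-\log F(x')-(x-x')|\le2D .
\]
\end{prop}

Write sites as $(i,y')$ with $y'\in\Z^{d-1}$, and call $\{i\}\times\Z^{d-1}$ the slice $i$. Let $\ph_i=\ph(i,\cdot)$, and let $\nabla'$ be the gradient within a slice. Let $A(i)$ be the $(d-1)$-dimensional volume of the section of $B$ at first coordinate $i$.

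\begin{lemma}\label{lem:slice}
Let $V\in G$, $\ld_1\le E+R^{-3}$ and $D/2\le M\le3X$. There is a slice $j$ with $\nu A(j)=M+o(D)$, containing at most $R^{d-6/5}$ sites of $\mathcal X$, with the following properties.
\begin{enumerate}
\item[(i)] If slice $j$ is removed and the two parts of $\La$ are joined, the new principal eigenvalue is at most $\ld_1+\sigma(M+o(D))$.
\item[(ii)] If a new slice is inserted after slice $j$, with any potential that vanishes on $\{\ph_j>h\}$, the new principal eigenvalue is at most $\ld_1-\sigma(M-o(D))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to $O(R^{-3-1/80})$, an error which is $o(\sigma D)$. Put $r=\lfloor R^{1/5}\rfloor$.

\emph{Choice of the slice.} We have $|A(i)-A(i')|\le CR^{d-1}(|i-i'|/R)^{1/2}$. So there are $\lfloor R^{39/40}\rfloor$ consecutive integers $j$ with $\nu A(j)=M+o(D)$. By averaging (\ref{layer}) and (\ref{shape}) over them, we find one such that:
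\begin{itemize}
\item the sites and edges in slices $j-1,j,j+1$, and the edges between them, contribute at most $CR^{-1-1/40}$ to $\|\ph-\ph_B\|_*^2$;
\item $\|\ph_j1_{\{\ph_j\le h\}}\|^2\le R^{-7/2}$;
\item the slices $j-r-1,\dots,j$ contain at most $R^{d-6/5}$ sites of $\mathcal X$.
\end{itemize}
The last condition implies that $\ph_j\ne0$, so slice $j$ meets $\La$.

Let $\delta_i=\ph_{i+1}-\ph_i$. Let $g$ be the continuum derivative $\partial_1\ph_B$ on slice $j$, taken to be zero off $B$. Then $|g|\le Ch$, $\|g\|^2\le CR^{-3}$ and $\|\nabla'g\|^2\le CR^{-4}$. The first condition gives
\begin{equation}\label{delta}
\|\delta_{j-1}-g\|^2+\|\delta_j-g\|^2\le CR^{-3-1/40}.
\end{equation}
It also shows that $\beta=\|\nabla'\ph_j\|^2-\ld_1\|\ph_j\|^2$ satisfies
\[
\|g\|^2-\beta\approx\int_{B\cap\{y_1=j\}}\bigl(|\partial_1\ph_B|^2-|\nabla'\ph_B|^2+E\ph_B^2\bigr).
\]
The integrand is the first component of the field $2\,\partial_1\ph_B\nabla\ph_B-(|\nabla\ph_B|^2-E\ph_B^2)\mathbf e_1$. This field is divergence free in $B$, and its normal component on the sphere is $|\nabla\ph_B|^2n_1$. By Rellich's identity, $|\nabla\ph_B|^2=2E/(d\omega_dR^d)=\nu\sigma$ on the sphere. Integrating over the cap cut off by the slice, we obtain
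\begin{equation}\label{stress}
\|g\|^2-\beta\approx\sigma\nu A(j).
\end{equation}

\emph{A corrector.} For $j_0\in\{j-1,j\}$, put $v_{j_0-i}=(1-i/r)g$ for $0\le i\le r$, and $v=0$ on the other slices. Then reset $v$ to zero on obstacles and outside $\La$. A site that is reset lies in $\mathcal X$ or outside $B$. There are at most $R^{d-6/5}+CrR^{d-1}(r/R)^{1/2}\le CR^{d-6/5}$ such sites, and each changes $\|\nabla v\|^2$ by $O(h^2)$. Consequently
\begin{equation}\label{corr}
\|v_{j_0}-g\|^2\le CR^{-3-1/5},\qquad\|\nabla v\|^2\approx\|g\|^2,\qquad\|v\|^2\le CR^{-14/5}.
\end{equation}
In the middle relation, the main term is the jump between slices $j_0$ and $j_0+1$.

In each of the two cases below, $\mathcal Q(u)$ denotes the new energy of $u$ minus $\ld_1\|u\|^2$.

\emph{Removal.} Let $u$ be $\ph$ with slice $j$ deleted. Since $\En(\ph)=\ld_1$ and $V\ge0$,
\[
\mathcal Q(u)\le-\beta+2\langle\delta_{j-1},\delta_j\rangle .
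\]
The eigenvalue equation holds for $u$ on the slices before $j-1$, and has residual $-\delta_j$ on slice $j-1$. Take $j_0=j-1$. By (\ref{delta})--(\ref{corr}),
\[
\mathcal Q(u+v)\le-\beta+2\langle\delta_{j-1},\delta_j\rangle-2\langle\delta_j,v_{j-1}\rangle+\|\nabla v\|^2\approx\sigma\nu A(j).
\]
Since $\|u+v\|^2=1+O(R^{-1/2})$, this proves (i).

\emph{Insertion.} Suppose first that the new potential vanishes on the whole new slice. Let $u$ be $\ph$ with slice $j$ repeated. Then $\mathcal Q(u)=\beta$. The equation holds before slice $j$, and has residual $\delta_j$ on slice $j$. With $j_0=j$,
\[
\mathcal Q(u-v)\le\beta-2\langle\delta_j,v_j\rangle+\|\nabla v\|^2\approx-\sigma\nu A(j).
\]
Now set the test function to zero at those sites of the new slice where $\ph_j\le h$. This is a change of norm at most $R^{-7/4}$, and the gradient of $u-v$ on the edges touching that slice has norm $O(R^{-3/2})$. So $\mathcal Q$ changes by $O(R^{-13/4})$. The energy of the resulting function does not depend on the new potential off $\{\ph_j>h\}$. Its squared norm is again $1+O(R^{-1/2})$, and (ii) follows.
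\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slope}]
By monotonicity, it suffices to prove the bound with $D$ in place of $2D$ when $x-x'\ge D$.

On $G\cap\{\ld_1\le E+x\sigma\}$, apply (ii) with $M=x-x'+D/4$. Some fixed $j$ is selected on a part of this event of probability at least $F(x)/(2\ell)$. Insert an independent slice after it. Since $\nu|\{\ph_j>h\}|=M+o(D)$, the new slice vanishes on that set with conditional probability $e^{-M+o(D)}$. The enlarged potential is i.i.d.\ on a box contained in $\La_{\ell+1}$. By Lemma \ref{lem:IMS} and Corollary \ref{cor:NF},
\[
e^{-M+o(D)}F(x)\le\PP\bigl(\ld_1(\La_{\ell+1})\le E+(x'-1)\sigma\bigr)\le CF(x').
\]

On $G\cap\{\ld_1\le E+x'\sigma\}$, apply (i) with $M=x-x'-D/4$. There are $e^{o(D)}$ possibilities for $j$, for $B$ and for the part of $\mathcal X$ in slice $j$. Fix them. The other sites of $B$ in slice $j$ are free of obstacles with probability $e^{-M+o(D)}$, independently of the remaining slices. Once joined, those slices must have principal eigenvalue at most $E+x\sigma$, and this has probability at most $F(x)$. Hence $F(x')\le e^{-M+o(D)}F(x)$.
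\end{proof}

\section{Switches and their effect on the eigenvalue}

Write $V(y)=\eta(y)W(y)$, with $0\cdot\infty=0$. Here $\eta(y)$ is Bernoulli with mean $q=1-p$, $W(y)\in[b,\infty]$ has the law of $V(0)$ given $V(0)>0$, and all these variables are independent. The changes made in this section and the next keep $W$ fixed.

Tile $\La$ by cubes of side $2\rho+1$, called \emph{cells}. In coordinates centered in a cell $\Ga$, its \emph{rim} is $\{|y|_\infty=\rho\}$, its \emph{core} is $\{|y|_\infty<\rho\}$, and its \emph{corridor} is $\{i\mathbf e_1:0<i<\rho\}$. The cell is a \emph{switch} if $\eta=0$ on the rim and the corridor, and $\eta=1$ at all other sites except possibly the center. A switch is \emph{closed} if its center is an obstacle, and \emph{open} otherwise. The choice of $\rho$ ensures that, for any fixed $C$,
\[
\rho^C=o(\log R),\qquad e^{-c\rho}=o(\log^{-C}R).
\]

For any cell and any $y\in\Ga$, summing along paths gives
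\begin{equation}\label{poin}
\|v\|_{\Ga^+}^2\le\rho^C\Bigl(v(y)^2+\sum_{\text{edges in }\Ga^+}|\nabla v|^2\Bigr).
\end{equation}
Taking $y$ to be an obstacle shows that, for admissible $v$,
\begin{equation}\label{poin2}
\sum_{\Ga\text{ a switch}}\|v\|_{\Ga^+}^2\le\rho^C\En(v).
\end{equation}

Given a function $u$ on the rim of a switch, extend it to the core so as to minimize the energy, with the switch open. Let $a_\Ga(u)$ be the value of the extension at the center. Let $g_\Ga$ be the diagonal value, at the center, of the Dirichlet Green function of $H$ in the open core. Closing the switch raises the minimal energy by
\begin{equation}\label{schur}
\min_t\bigl(t^2/g_\Ga+W(a_\Ga(u)+t)^2\bigr)=\gamma_\Ga\,a_\Ga(u)^2,\qquad\gamma_\Ga=(g_\Ga+1/W)^{-1},
\end{equation}
where $W$ is taken at the center. The center is adjacent to an obstacle, so $c\le\gamma_\Ga\le C$. Neither $\gamma_\Ga$ nor the functional $a_\Ga(\cdot)$ depends on the state of any switch. For the ground state $\ph$, put
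\[
a_\Ga=a_\Ga(\ph),\qquad e_\Ga=\gamma_\Ga a_\Ga^2/\sigma,\qquad\bar\ph(y)=\sum_{z\sim y}\ph(z).
\]

\begin{lemma}\label{lem:switch}
Suppose that $\ld_1\le2E$.
\begin{enumerate}
\item[(i)] $|a_\Ga(u)|\le e^{-c\rho}\|u\|_\Ga$ for all $u$, and $a_\Ga\le e^{-c\rho}\max\{\bar\ph(y):y\in\Ga\text{ an obstacle}\}$.
\item[(ii)] $\|\ph\|_{\Ga^+}\le R^{o(1)}a_\Ga$. If $\Ga$ is open, then $\ph\le Ca_\Ga$ at the center and its neighbors.
\item[(iii)] Closing a family of open switches raises $\ld_1$ by at most $(1+o(1))\sigma\sum e_\Ga$. Opening a family of closed switches lowers it by at least $(1-o(1))\sigma\sum e_\Ga$. The sums run over the family, and $\sigma\sum e_\Ga=o(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $a_\Ga(u)=\sum_zK(z)u(z)$. Here $K$ is the hitting distribution on the rim of a walk started at the center and killed with probability $V/(2d+V)$ at each visit to a site. Every site of the core is an obstacle or is adjacent to one, so $\sum K\le e^{-c\rho}$. Each site charged by $K$ is adjacent to an obstacle, except for $z_0=\rho\mathbf e_1$. The eigenvalue equation gives
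\begin{equation}\label{harn}
\ph(z)\le2d\,\ph(y)\qquad\text{if }z\sim y,\ y\in\La\text{ and }V(y)=0 .
\end{equation}
Applying this with $z=z_0$ and $y=z_0+\mathbf e_2$ completes the proof of (i).

The rim is connected because $d\ge2$. By (\ref{harn}), $\ph\le e^{C\rho}\ph(z_0)$ on the rim and its neighbors. Following the corridor shows that $a_\Ga\ge(2d)^{-\rho}\ph(z_0)$. On the core, $\ph$ differs from its minimizing extension, for the actual potential, by $\ld_1$ times the Green operator applied to $\ph$. This difference is at most $C\rho^2E\max_\Ga\ph$. The maximum principle now gives the first part of (ii). For an open switch it follows that $\ph\le2a_\Ga$ at the center, and (\ref{harn}) handles the neighbors.

For (iii), replace $\ph$ in each flipped core by the minimizing extension for the new state. By (\ref{schur}), the new energy is at most $\ld_1+\sigma\sum e_\Ga$ when closing, and at most $\ld_1-\sigma\sum e_\Ga$ when opening. The squared norm is at least $1-\sum\|\ph\|_\Ga^2$. This last sum is at most $\rho^CE$ by (\ref{poin2}), so (i) gives $\sigma\sum e_\Ga=o(E)$. By (ii) the same sum is at most $R^{o(1)}\sigma\sum e_\Ga$. The loss of norm therefore costs only $R^{-2+o(1)}\sigma\sum e_\Ga$ in the Rayleigh quotient.
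\end{proof}

We also need to know how the ground state itself responds to a change of potential. The proof is in the appendix.

\begin{lemma}\label{lem:pert}
Let $V$ and $V'$ be regular and agree off $T\subset\La$. Let $\ph,\ph'$ be their ground states, with eigenvalues $\ld_1\le E+R^{-3}$ and $\ld_1'\le(1+o(1))E$. Suppose that $Z\supset T^+$ and $K\ge1$ satisfy $\|v\|_Z^2\le K\En'(v)$ for all $v$ admissible for $V'$. Then
\[
\|\ph-\ph'\|_Z\le CK\|\ph\|_{T^+}.
\]
\end{lemma}

\section{Proof of the main estimate}

We now select many switches of nearly equal effect, by a rule that does not look at their states. Let $V^\circ$ be the potential with all switches closed, and let $e_\Ga^\circ$ be the numbers $e_\Ga$ computed from its ground state. Put $\tau=1+1/\log R$. Among the integer powers $\ep$ of $\tau$ with $R^{-5\kappa}\le\ep\le1/\log R$, choose the least one that maximizes the sum of $e_\Ga^\circ$ over
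\[
\mathcal R=\{\Ga:\ \ep\le e_\Ga^\circ<\tau\ep\}.
\]
Put $n=|\mathcal R|$. If $V^\circ$ does not have a unique ground state, set all $e_\Ga^\circ=0$.

\begin{thm}\label{thm:res}
There is an event $\mathcal A\subset\{\ld_1\le E\}$ with $\PP(\mathcal A)=(1-o(1))F(0)$ on which
\[
n\ep^2\ge R^{d-1-7\kappa}\qquad\text{and}\qquad\sum_{\Ga\in\mathcal R}|e_\Ga-\ep|=o(n\ep).
\]
\end{thm}

Write $G_0=G\cap\{\ld_1\le E\}$. The theorem follows from the next two lemmas. The first says that obstacles rarely sit where $\ph$ is large. The second says that switches do occur where $\ph$ is not too small.

\begin{lemma}\label{lem:high}
There is a constant $C_1$ such that, outside a subset of $G_0$ of probability $o(F(0))$, the sum of $\bar\ph(y)^2$ over the obstacles $y\in\La$ with $\bar\ph(y)\ge h\log R$ is at most $C_1h^2D$.
\end{lemma}

\begin{lemma}\label{lem:pattern}
Outside a subset of $G_0$ of probability $o(F(0))$,
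\[
\sum_{\Ga\text{ a switch}}\|\ph\|_{\Ga^+}^2\ge h^2R^{d-1-\kappa}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Let $\mathcal A$ be the part of $G_0$ on which both conclusions hold, and let $\Sigma$ be the sum of $e_\Ga$ over all switches. By Lemmas \ref{lem:pattern} and \ref{lem:switch}(ii), $\Sigma\ge R^{d-1-\kappa-o(1)}$.

Apply Lemma \ref{lem:pert} to $V$ and $V^\circ$. Take for $T$ the centers of the open switches, and for $Z$ the union of the $\Ga^+$ over all switches. Lemma \ref{lem:switch}(iii) and (\ref{poin2}) verify the hypotheses with $K=\rho^C$. Lemma \ref{lem:switch}(ii) gives $\|\ph\|_{T^+}^2\le C\sigma\Sigma$. By Lemma \ref{lem:switch}(i) we conclude that
\begin{equation}\label{close}
\sum_\Ga\bigl(\sqrt{e_\Ga}-\sqrt{e_\Ga^\circ}\bigr)^2\le e^{-c\rho}\,\Sigma .
\end{equation}

At an obstacle with $V(y)<\infty$ we have $V(y)\ph(y)\ge c\bar\ph(y)$. Summing the eigenvalue equation therefore shows that the sum of $\bar\ph$ over all obstacles in $\La$, hard ones included, is at most $C\ld_1\|\ph\|_1\le ChR^{d-1}$. So $\sum\sqrt{e_\Ga}\le CR^{d-1}$ by Lemma \ref{lem:switch}(i).

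Three classes of switches now contribute only $o(\Sigma)$ to $\Sigma$:
\begin{itemize}
\item those with $e_\Ga<R^{-4\kappa}$, which contribute at most $CR^{d-1-2\kappa}$;
\item those with $e_\Ga>\log^{-2}R$, which contribute at most $CD$ by Lemmas \ref{lem:switch}(i) and \ref{lem:high};
\item those with $|\sqrt{e_\Ga}-\sqrt{e_\Ga^\circ}|>\frac12\sqrt{e_\Ga}$, by (\ref{close}).
\end{itemize}
For the remaining switches, the $e_\Ga^\circ$ sum to at least $\Sigma/5$ and lie in the $O(\log^2R)$ available intervals $[\ep,\tau\ep)$. Hence $n\ep\ge\Sigma/\log^3R$, which gives the first assertion. The right side of (\ref{close}) is then $o(n\ep)$, and the second assertion follows from Schwarz's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:high}]
Suppose that the sum exceeds $C_1h^2D$. Then there is a set $T$ of such obstacles, all of the same parity, with $\sum_T\bar\ph^2\ge C_1h^2D/2$ and $|T|\le C_1D/\log^2R$. Remove them, and replace $\ph(y)$ by $\bar\ph(y)/(2d)$ for $y\in T$. The norm does not decrease, and the energy drops by at least
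\[
\Bigl(\frac1{2d}-\frac1{2d+b}\Bigr)\sum_T\bar\ph^2 .
\]
For large $C_1$, the new eigenvalue is thus at most $E-3D\sigma$. For fixed $T$ this has probability at most $p^{-|T|}F(-3D)$. Summing over $T$ and using Proposition \ref{prop:slope}, we get the bound $e^{o(D)}e^{-D}F(0)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pattern}]
Let $\mathcal B\subset G_0$ be the event that the inequality fails, and put $k=\lfloor R^{d-1-\kappa}\rfloor$. We plant $k$ new switches in a configuration from $\mathcal B$. There are many ways to do so, and the planted switches can nearly be recognized afterwards.

\emph{Step 1: where to plant.} Put $K_0=\rho^{d+2}$. We claim that on $G_0$ there is a family $\mathcal L$ of at least $cR^{d-1}\rho^{-d}$ cells, each containing a site $y_\Ga$ with a neighbor $z_\Ga$, such that
\begin{equation}\label{cand}
\ph(y_\Ga)>h,\qquad\ph(y_\Ga)-\ph(z_\Ga)\ge h\log^{-3}R,\qquad\max_{\Ga^+}\ph\le K_0h .
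\end{equation}
Let $\psi=(\ph\wedge2h-h)_+$. By (\ref{low}) and the lattice isoperimetric inequality, $\sum|\nabla\psi|\ge chR^{d-1}$. By (\ref{layer}), the edges with $|\nabla\psi|<h\log^{-3}R$ contribute $o(hR^{d-1})$. Assign each other edge to the cell containing its higher endpoint. Each cell receives a total of at most $C\rho^dh$.

Suppose that a cell receives an edge and has $\max_{\Ga^+}\ph>K_0h$. Since $\Ga^+$ also contains a site with $\ph<2h$, the function $\ph\wedge K_0h$ has energy at least $cK_0^2h^2/\rho$ in $\Ga^+$. By (\ref{flux}) there are at most $C\rho R^{d-1}/K_0$ such cells, and together they receive $o(hR^{d-1})$. The other cells that receive an edge form $\mathcal L$.

\emph{Step 2: a Hardy inequality.} We use $\sqrt\ph$ as a supersolution, as in \cite{KPP}. For $\ph(y)>0$ and $z\sim y$, put $t_{yz}=(\ph(z)/\ph(y))^{1/2}$. If also $\ph(z)>0$, then
\[
(v(y)-v(z))^2\ge(1-t_{yz})v(y)^2+(1-t_{zy})v(z)^2 .
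\]
If $\ph(z)=0$, then every admissible $v$ vanishes at $z$, and the same holds without the last term. Now $1-t=\frac12(1-t^2)+\frac12(1-t)^2$ and $\sum_z(1-t_{yz}^2)=\ld_1-V(y)$. Summing over edges gives
\[
\En(v)\ge\tfrac12\sum_{\ph(y)>0}v(y)^2\sum_{z\sim y}(1-t_{yz})^2 .
\]
By (\ref{cand}), it follows that $\sum_{\Ga\in\mathcal L}v(y_\Ga)^2\le R^{o(1)}\En(v)$.

For $S\subset\mathcal L$ with $|S|\le k$, let $V^S$ be obtained by turning each cell of $S$ into an open switch. Denote its form and ground state by $\En^S$ and $\ph^S$, and let $T$ be the union of these cells. The potential $V^S$ is regular. The test function $\ph1_{T^c}$ and (\ref{cand}) show that
\begin{equation}\label{cost}
\ld_1(V^S)\le E+\rho^Ck\sigma\le E+R^{-3}.
\end{equation}
Let $Z$ be the union of the $\Ga^+$ over $\mathcal L$ and over the switches of $V$. If $v$ is admissible for $V^S$, then $v1_{T^c}$ is admissible for $V$, and $\En(v1_{T^c})\le\rho^C\En^S(v)$ by (\ref{poin2}). Together with (\ref{poin}) and (\ref{poin2}), the Hardy inequality therefore gives
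\[
\|v\|_Z^2\le R^{o(1)}\En^S(v),
\]
uniformly in $S$.

\emph{Step 3: most planted switches are visible.} Apply Lemma \ref{lem:pert} to the pair $V,V^S$, and then to the pair $V^S,V^{S\setminus\Ga}$ for $\Ga\in S$. We obtain
\begin{equation}\label{two}
\|\ph-\ph^S\|_Z^2\le R^{o(1)}kh^2,\qquad\ph^{S\setminus\Ga}(y_\Ga)\le R^{o(1)}\|\ph^S\|_{\Ga^+}.
\end{equation}
By the first bound, for any $S$ at most $R^{o(1)}k$ cells of $\mathcal L$ have $\ph^S(y_\Ga)<h/2$.

Choose $S$ uniformly among the $k$-subsets of $\mathcal L$, and then $\Ga$ uniformly in $S$. Given $S\setminus\Ga$, the cell $\Ga$ is uniform on the rest of $\mathcal L$. So $\ph^{S\setminus\Ga}(y_\Ga)<h/2$ with probability at most $R^{-\kappa+o(1)}$.

Call a switch of $V^S$ \emph{visible} if $\|\ph^S\|_{\Ga^+}\ge\zeta h$. By the second bound in (\ref{two}) and Markov's inequality, we can choose a deterministic $\zeta=R^{-o(1)}$ so that, for at least half of the $k$-subsets $S$, all but $k/\log R$ cells of $S$ are visible. Call these subsets \emph{good}.

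On $\mathcal B$, (\ref{cand}) and (\ref{two}) show that the sum of $\|\ph^S\|_{\Ga^+}^2$ over all switches of $V^S$ is at most $R^{o(1)}kh^2$. So $V^S$ has at most $R^{o(1)}k$ visible switches.

\emph{Step 4: counting.} Condition on $W$, and consider the pairs $(V,S)$ with $V\in\mathcal B$ and $S$ good. To recover such a pair from $V^S$, it is enough to specify at most $k$ of its visible switches, at most $k/\log R$ further cells, and the old values of $\eta$ in $k$ cells. Each of these choices can be made in $R^{o(1)k}$ ways. Also, the probability of $V$ is at most $e^{C\rho^dk}$ times that of $V^S$. Sum over the pairs and integrate over $W$. By (\ref{cost}) and Proposition \ref{prop:slope},
\[
\tfrac12\Bigl(\frac{cR^{d-1}\rho^{-d}}{k}\Bigr)^k\PP(\mathcal B)\le R^{o(1)k}F(\rho^Ck)\le R^{o(1)k}e^{\rho^Ck+2D}F(0).
\]
Since $D\le k$, this gives $\PP(\mathcal B)\le R^{-(\kappa-o(1))k}F(0)$.
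\end{proof}

\section{Final asymptotics}

\subsection{The ratio limit}

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
Let $k$ now be the number of closed switches in $\mathcal R$, and let $\mathcal C_{\ep,n,k}$ be the event that $(\ep,n,k)$ takes a given value. There are at most $R^C$ possible values.

Whether a cell is a switch does not depend on its center. So, given $W$ and $V^\circ$, the states of the switches are independent. In particular $k$ has the binomial law $b_n(k)=\binom nkq^kp^{n-k}$, and given $k$ the closed switches form a uniform subset of $\mathcal R$.

For $m>0$, close $m$ uniformly chosen open switches of $\mathcal R$. For $m<0$, open $|m|$ uniformly chosen closed ones. This operation carries $\PP(\,\cdot\mid\mathcal C_{\ep,n,k})$ to $\PP(\,\cdot\mid\mathcal C_{\ep,n,k+m})$. Suppose that we start in $\mathcal A$ and choose from at least $cn$ switches. By Theorem \ref{thm:res} and Markov's inequality, the chosen $e_\Ga$ sum to $(1+o(1))|m|\ep$ with probability $1-o(1)$. Lemma \ref{lem:switch}(iii) therefore gives
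\begin{equation}\label{move}
\PP\bigl(\mathcal C_{\ep,n,k+m},\ \ld_1\le E+\sigma(m\ep+o(|m|\ep))\bigr)\ge(1-o(1))\,\frac{b_n(k+m)}{b_n(k)}\,\PP(\mathcal C_{\ep,n,k}\cap\mathcal A).
\end{equation}

We need only consider values with $n\ep^2\ge R^{d-1-7\kappa}$. Define $\theta$ by $k=qn-pqn\ep\theta$. The ratio of consecutive binomial weights is increasing in $\theta$, and for bounded $\theta$,
\begin{equation}\label{bin}
\frac{b_n(k+1)}{b_n(k)}=\frac{1+q\ep\theta}{1-p\ep\theta+1/(qn)}=e^{\ep(\theta+o(1))}.
\end{equation}
If $|m|\ep\le2D\log R$, then $|m|=o(n\ep)$, so passing from $k$ to $k+m$ changes $\theta$ by $o(1)$.

We first show that $\theta$ is close to $1$. Fix $\delta\in(0,1)$, and let $m_0=\lceil D\log R/\ep\rceil$ and $M=m_0\ep$. If $\theta>1+\delta$, at least $pn$ switches of $\mathcal R$ are open. Then (\ref{move}) with $m=m_0$ gives
\[
\PP(\mathcal C_{\ep,n,k}\cap\mathcal A)\le2e^{-(1+\delta/2)M}F((1+o(1))M).
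\]
If $\theta<1-\delta$, at least $qn/2$ are closed, and $m=-m_0$ gives
\[
\PP(\mathcal C_{\ep,n,k}\cap\mathcal A)\le2e^{(1-\delta/2)M}F(-(1-o(1))M).
\]
By Proposition \ref{prop:slope}, both right sides are at most $e^{-D}F(0)$ for small $E$. Summing over $(\ep,n,k)$, we find that
\[
\PP(\mathcal A,\ |\theta-1|\le\delta)=(1-o(1))F(0).
\]

Now fix $s\in\R$. Apply (\ref{move}) with $m=\lfloor s/\ep\rfloor$ to all triples with $|\theta-1|\le\delta$. The events on the left are disjoint, so (\ref{bin}) gives
\[
F(s+o(1))\ge\bigl(e^{s-\delta|s|}-o(1)\bigr)F(0).
\]
By Corollary \ref{cor:NF}, this becomes
\[
N(E+(s+o(1))\sigma)\ge\bigl(e^{s-\delta|s|}-o(1)\bigr)N(E-C\sigma/R).
\]
The function $N$ is monotone, $s$ and $\delta$ are arbitrary, and $\sigma(E+O(\sigma(E)))\sim\sigma(E)$. It follows that, for every $s\in\R$,
\[
\liminf_{E\downarrow0}N(E+s\sigma(E))/N(E)\ge e^s .
\]
For the reverse inequality, put $E'=E+s\sigma(E)$. For small $E$ we have $E\ge E'-(s+\delta)\sigma(E')$. Hence $\liminf N(E)/N(E')\ge e^{-s-\delta}$, and we let $\delta\downarrow0$.
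\end{proof}

\subsection{The limit law}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Take $E=E_L$. The convergence in Theorem \ref{thm:ratio} is locally uniform, by monotonicity, and it gives $L^dN(E+s\sigma)\to e^s$. By Corollary \ref{cor:NF}, $I(E)\sim d\log L$, so that $\sigma\sim\sigma_L$. The same corollary gives $F(s)\sim(\ell/L)^de^s$.

Place $(1+o(1))(L/\ell)^d$ translates of $\La$ in $\La_L$, on a grid of spacing $\ell+1$. Let $\mu_1\le\mu_2\le\cdots$ be their principal eigenvalues, with ground states $\ph^{(k)}$. The boxes are independent. So the values $(\mu_k-E)/\sigma$, paired with the positions of their boxes divided by $L$, converge to the stated Poisson process. By Lemma \ref{lem:G}, the event $G$ holds in all the boxes with probability tending to one.

No edge joins two boxes, so $\ld_k(\La_L)\le\mu_k$ by the min-max principle. For fixed $s$, the difference
\[
N_{\La_L}(E+s\sigma)-\#\{k:\mu_k\le E+s\sigma\}
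\]
is thus a nonnegative integer. By Lemma \ref{lem:IMS}, its mean is at most $(L+1)^dN(E+s\sigma)-e^s+o(1)$, which tends to zero. Applying this on a fine finite grid of values of $s$ shows that $(\mu_k-\ld_k(\La_L))/\sigma\to0$ in probability, for each $k$.

It remains to identify the eigenfunctions. In the rest of the proof, estimates hold in probability. Suppose that $\|\psi_i-\ph^{(i)}\|\to0$ for $i<k$. We have
\[
\sum_i\langle\ph^{(k)},\psi_i\rangle^2\bigl(\ld_i(\La_L)-\ld_k(\La_L)\bigr)=\mu_k-\ld_k(\La_L)=o(\sigma).
\]
The terms with $i<k$ are $o(\sigma)$, because $\ph^{(k)}\perp\ph^{(i)}$. The gap $(\ld_{k+1}(\La_L)-\ld_k(\La_L))/\sigma$ has a strictly positive limit in law. Hence $\sum_{i>k}\langle\ph^{(k)},\psi_i\rangle^2\to0$, and $\|\psi_k-\ph^{(k)}\|\to0$ after a choice of sign.

By (\ref{shape}), $\psi_k$ is then asymptotic in $\ell^2$ to $\ph_B$, for a ball $B$ of radius $R$ meeting the $k$-th box. Its median $x_k$ lies within $o(R)$ of the center of $B$. This gives both remaining assertions.
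\end{proof}

\noindent{\bf Remark.} In \cite{DX} the obstacles are hard, $p>p_c$, and only the infinite cluster is relevant. The limit of the eigenvalues is unchanged by this restriction. By \cite{DuS,Pi}, there is a $c>0$ such that the infinite cluster fills at least a fraction $c$ of a cube of side $t$, except with probability $Ce^{-ct^{d-1}}$. So with probability $1-o(1)$ it does so in every cube of side $\lfloor R/d\rfloor$ within distance $2R$ of $\La$. By Harris' inequality this remains true given $\{\ld_1\le E+s\sigma\}$. On $G$, the support of $\ph$ is connected and covers all but $o(R^d)$ sites of $B$, so it lies in the infinite cluster. With probability tending to one, the $k$-th eigenvalue of the restricted operator is therefore between $\ld_k(\La_L)$ and $\mu_k$.

\section{Appendix}

\subsection{Interpolation and bracketing}

\begin{lemma}\label{lem:interp}
Let $w$ have finite support $\Omega\subset\Z^d$, and let $\tilde w$ be its multilinear interpolation. Then $|\{\tilde w\ne0\}|\le|\Omega|+C|\partial\Omega|$, and
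\[
c\|\nabla w\|^2\le\int|\nabla\tilde w|^2\le\|\nabla w\|^2,\qquad\|w\|^2-C\|\nabla w\|^2\le\int\tilde w^2\le\|w\|^2 .
\]
\end{lemma}

\begin{proof}
A unit cube on which $\tilde w\not\equiv0$ has all its vertices in $\Omega$, or else contains an edge of $\partial\Omega$. On each cube, $\tilde w$ is a convex combination of the vertex values, and $\partial_i\tilde w$ is a convex combination of the differences in direction $i$. Jensen's inequality gives the upper bounds. The defect in the bound for $\tilde w^2$ is a variance of the vertex values, which is controlled by the squared differences on that cube. The lower bound for the gradient is an equivalence of norms on a single cube.
\end{proof}

\begin{lemma}\label{lem:IMS}
For all $E'$ and all large integers $l$,
\[
(l+1)^{-d}\,\EE N_{\La_l}(E')\le N(E')\le(1+Cl^{-1/2})\,l^{-d}\,\EE N_{\La_l}(E'+C/l).
\]
\end{lemma}

\begin{proof}
For the first inequality, apply the min-max principle to translates of $\La_l$ separated by single layers of sites.

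For the second, cover $\Z^d$ periodically by translates of $\La_l$ with overlaps of width of order $\sqrt l$. Choose $\chi_i$ supported in them, with $\sum\chi_i^2=1$ and $|\nabla\chi_i|\le Cl^{-1/2}$. The IMS localization formula reads
\[
\sum_i\En(\chi_iu)=\En(u)+\sum_{\{y,z\}}u(y)u(z)\sum_i(\chi_i(y)-\chi_i(z))^2\le\En(u)+\frac Cl\|u\|^2 .
\]
The map $u\mapsto(\chi_iu)_i$ is an isometry. By min-max, $N_{\La_L}(E')$ is at most the sum of the counting functions, at $E'+C/l$, of the translates meeting $\La_L$. Take expectations and let $L\to\infty$.
\end{proof}

\subsection{Perturbation of the ground state}

\begin{proof}[Proof of Lemma \ref{lem:pert}]
The function $u=\ph1_{T^c}$ is admissible for $V'$. The residual $f=(H'_\La-\ld_1)u$ is supported in $T^+$, and $\|f\|\le C\|\ph\|_{T^+}$. Write $u=\alpha\ph'+v$ with $v\perp\ph'$, so that $0\le\alpha\le1$. Since the second eigenvalue of $V'$ is at least $2^{1/d}E$,
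\[
c\,\En'(v)\le\langle(H'_\La-\ld_1)v,v\rangle=\langle f,v\rangle\le\|f\|\,(K\En'(v))^{1/2}.
\]
Hence $\|v\|_Z\le CK\|f\|$ and $\|v\|^2\le CK\|f\|^2/E$. Next, $(1-\alpha)^2\le1-\alpha^2=\|\ph\|_T^2+\|v\|^2$ and $\|\ph'\|_Z^2\le2KE$. So $(1-\alpha)\|\ph'\|_Z\le CK\|\ph\|_{T^+}$. The lemma now follows from the identity $\ph-\ph'=\ph1_T+v-(1-\alpha)\ph'$.
\end{proof}

\end{document}
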